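\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sc}{\mathrm{Sc}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\er}{\mathcal{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Fully Dynamic Laplacian Solvers and $k$-Step Random Walks\\ in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a data structure that solves the Laplacian system $Lx=b$ while both the weighted graph and an arbitrary, possibly dense, vector $b$ change. It reports the energy of the solution and any requested entries of an $\eps$-approximate solution, in $n^{o(1)}$ amortized time per update and per entry, for every $\eps=n^{-o(1)}$. The earlier bound for arbitrary $b$ was $\widetilde O(n^{11/12}\eps^{-5})$, on unweighted graphs of bounded degree. In the same time we locate the edges that carry a large share of the energy, and maintain the residual of least squares regression on a graph. As a consequence, for fixed $\eps$, cut values and electrical energies of the $k$-step random walk graph can be maintained within $1\pm\eps$ in $n^{o(1)}$ time per update, for any polynomially bounded $k$. The algorithms are randomized and assume an oblivious adversary.
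\end{abstract}

\section{Introduction}

Long random walks and Laplacian linear systems describe the same global structure of a graph, and many algorithms use one to compute the other. The $k$-step walk on a weighted graph $G$ is the one-step walk on another graph $G^k$, which is usually too dense to write down. Cheng et al.~\cite{CCLPT15} showed how to sample a spectral sparsifier of $G^k$ directly from $G$. Jindal, Kolev, Peng and Sawlani~\cite{JKPS17} reduced the time to about $m+k^2\eps^{-2}n\log^4 n$. They also suggested a next step, which is to maintain $G^k$ under insertions and deletions in $G$, as Abraham et al.~\cite{ADKKP16} had done for sparsifiers of $G$ itself.

In weighted graphs this cannot be done quickly with an explicit sparsifier. Take a star with $n$ unit edges, and join its center to a new vertex $z$ by an edge of weight $n$. Ignoring loops, the degree of $z$ in $G^2$ jumps from $0$ to $n/2$, while all other degrees are at most $1$. So every sparsifier gains $\Omega(n)$ edges. One can still hope to maintain what a sparsifier is used for: the quadratic form $x^TL_{G^k}x$, which includes cut values, and the energy $b^TL_{G^k}^\dagger b$. Here $x$ and $b$ may be dense, and change along with the graph.

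Already for $k=1$, the second task is the dynamic Laplacian solver problem of Durfee, Gao, Goranci and Peng~\cite{DGGP19}. They obtained $\widetilde O(n^{11/12}\eps^{-5})$ amortized time on unweighted graphs of bounded degree. The structures of~\cite{GLP21,BGJ22} track dense vectors and locate large currents in weighted graphs, with polynomial time per operation and error guarantees designed for interior point methods. Most other work concerns effective resistances, where $b$ has two nonzero entries. That case takes $n^{2/3+o(1)}\eps^{-O(1)}$ time per operation~\cite{CGHPS20}, with better bounds on expanders~\cite{PSYZ26} and on dense graphs under only insertions or only deletions~\cite{GKPZZ26}. Our main result, proved in Section~\ref{sec:solver}, handles every $b$ on every weighted graph.

\begin{theorem}[\textbf{Dynamic Laplacian Solver}]\label{thm:main}
Fix a constant $c\ge1$ and let $n^{-c}\le\eps\le1/2$. Consider an initially empty graph on $n$ vertices with weights $w_e\in[n^{-c},n^c]$, edge offsets $g_e\in[-n^c,n^c]$, and an initially zero vector $b\in[-n^c,n^c]^V$. An update inserts an edge with its weight and offset, deletes an edge, or changes one entry of $b$. There is a data structure that answers two kinds of queries.
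\begin{enumerate}
\item[(a)] Given $S\subseteq V$, and provided that $b$ is in the range of $L$, it returns $\nu=(b^TL^\dagger b)^{1/2}$ with error at most $\eps\nu+n^{-c}$. It also returns the entries on $S$ of a vector $\tilde x$ with $\norm{\tilde x-L^\dagger b}_L\le\eps\nu+n^{-c}$.
\item[(b)] It returns $\nu=\min_x\big(\sum_{e=uv}w_e(x_u-x_v-g_e)^2\big)^{1/2}$ with error at most $\eps\nu+n^{-c}$.
\end{enumerate}
For any sequence of $n^{O(1)}$ operations fixed in advance, with high probability all answers are correct and the amortized time per update, per query and per vertex of $S$ is
\begin{equation}\label{eq:time}
\exp\Big(O\big(\log^{20/21}n\,\log\log n+\sqrt{\log n\,\log(1/\eps)}\big)\Big).
\end{equation}
\end{theorem}

For integer data, $\nu$ is either zero or at least $n^{-O(1)}$, so the additive term can be removed by rounding tiny answers to zero. The bound~\eqref{eq:time} is $n^{o(1)}$ whenever $\eps=n^{-o(1)}$. Conditional lower bounds for inverse polynomial error~\cite{GHP18} indicate that some restriction on $\eps$ is needed. Corollary~\ref{cor:heavy} shows that the same time suffices to find all edges that carry an $\eps$ fraction of the energy. In Section~\ref{sec:walks} we use both parts of the theorem to return to random walks.

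\begin{theorem}[\textbf{Dynamic $k$-Step Walks}]\label{thm:walks}
Fix $\eps>0$ and let $k\le n^{O(1)}$. Let the edge weights of $G$ and the entries of $x$ and $b$ be polynomially bounded integers. Under edge insertions, edge deletions and changes to single entries of $x$ and $b$, one can report $(1\pm\eps)$-approximations to $x^TL_{G^k}x$ and, when $b$ is in the range of $L_{G^k}$, to $b^TL_{G^k}^\dagger b$. For any sequence of $n^{O(1)}$ operations fixed in advance, with high probability all answers are correct and the amortized time is $\exp(O(\log^{20/21}n\log\log n))$.
\end{theorem}

Like~\cite{CGHPS20}, we use a hierarchy of Schur complements, each smaller than the last by a factor of about $K$. For subpolynomial time, the number of changes that one update causes in the next level must not grow with $K$. This must hold for the right-hand side as well as for the graph.

Section~\ref{sec:schur} deals with the graph. We sample walks by extending an edge in both directions, as in~\cite{CCLPT15,JKPS17,DGGP19}, and we take the random initial terminals and the simulation of first visits from~\cite{DGGP19}. Sampling rates are certified by short paths in random subsamples, following Kapralov and Panigrahy~\cite{KP12}. These paths lie in greedy spanners, whose low recourse was noted in~\cite{BSS22}, and we limit their congestion in the spirit of~\cite{CKL22,KMP24}. Vertices that lie on many sampled walks become terminals. This idea appears statically in~\cite{GLP21}, and our online rule is adapted from online set cover~\cite{AAABN09}. The terminals now depend on the samples. We keep the estimator accurate by letting each walk affect the shared state only with small probability, and discarding it if it does.

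A small dynamic graph does not by itself give a solver. The earlier approach to dense vectors keeps estimating the projection of $b$ onto the terminals, and the resulting errors remain after the true energy has dropped. In Section~\ref{sec:solver} we never estimate this projection. We fix a reference flow that routes $b$ to the terminals, and use the Schur complement to measure how far from optimal it has become. Each time it must be recomputed, its energy falls by a factor $1-\Omega(\eps^2)$, so this happens rarely. The argument is an energy decrement of the kind used for weak regularity~\cite{FK99}. Finally, Section~\ref{sec:walks} expresses $G^k$ through a constant number of shifted Laplacians. Rational approximation was used for walks in the static setting in~\cite{OSV12}.

Our bounds are amortized, hold in the real RAM model, and do not cover adaptive adversaries. As in~\cite{DGGP19}, the vector $\tilde x$ is implicit, and different queries may use different vectors.

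\section{Background}

\subsection{Flows, Potentials and Walks}

Graphs are undirected and may have parallel edges. Each edge $e=uv$ has a fixed orientation. We write $A$ for the adjacency matrix, $d_v$ for weighted degrees, $D$ for the degree matrix, and
\[
L=L_G=D-A,\qquad L_{G^k}=D-A(D^{-1}A)^{k-1}.
\]
A flow $\phi$ has norm $\norm\phi=(\sum_e\phi_e^2/w_e)^{1/2}$ and net outflows $\dv\phi\in\mathbb R^V$. A potential $x\in\mathbb R^V$ induces the flow $(\nabla x)_e=w_e(x_u-x_v)$. Thus $Lx=\dv\nabla x$ and $\norm{\nabla x}=\norm x_L=(x^TLx)^{1/2}$. Let $\Pi$ be the orthogonal projection onto flows of the form $\nabla x$, so that $\norm{\Pi\phi}^2=(\dv\phi)^TL^\dagger(\dv\phi)$. We call $b$ a \emph{demand}, and say it is \emph{feasible} if it sums to zero on each component. The effective resistance is $\er(u,v)=\chi_{uv}^TL^\dagger\chi_{uv}$, where $\chi_{uv}=\mathbf 1_u-\mathbf 1_v$.

\subsection{Spectral Approximations and Schur Complements}

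We write $L'\approx_\eps L$ if $(1-\eps)L\preceq L'\preceq(1+\eps)L$. For $\eps\le1/2$ and feasible $b$, replacing $L$ by $L'$ then changes $b^TL^\dagger b$ by a factor $1\pm O(\eps)$, and changes $L^\dagger b$ by $O(\eps)\norm{L^\dagger b}_L$ in the seminorm $\norm\cdot_L$.

For a set $C$ of \emph{terminals}, the Schur complement $\Sc(G,C)$ is the quadratic form that maps $x\in\mathbb R^C$ to the least value of $\norm{\nabla\bar x}^2$ over extensions $\bar x$ of $x$. A minimizing extension is \emph{harmonic}, meaning that $L\bar x$ vanishes outside $C$. The following properties are standard; see for example~\cite{DGGP19}.

\begin{fact}\label{fact:schur}
Call a walk $P=(u_0,\dots,u_r)$ with edges $e_1,\dots,e_r$ an \emph{excursion} if its two ends are in $C$ and its other vertices are not. Put $w(P)=\prod_{j=1}^r w_{e_j}/\prod_{j=1}^{r-1}d_{u_j}$. Then
\[
x^T\Sc(G,C)\,x=\frac12\sum_{P}w(P)(x_{u_0}-x_{u_r})^2 .
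\]
Adding an edge inside $C$ adds its Laplacian to $\Sc(G,C)$. If a feasible $b$ is supported on $C$, then $L^\dagger b$ restricts to a solution of $\Sc(G,C)y=b$ with the same energy. For connected $u,v\in C$ we have $\chi_{uv}\chi_{uv}^T\preceq\er(u,v)\Sc(G,C)$.
\end{fact}

\subsection{Solvers, Distances and Concentration}

A parameter $\Lambda$ will bound the logarithms of all sizes and numbers. ``With high probability'' means with probability $1-2^{-c'\Lambda}$ for a constant $c'$ of our choice, which permits union bounds over $2^{O(\Lambda)}$ events. From here on, $c$ denotes sufficiently large constants, not always the same, and $n$ is assumed large.

\begin{fact}[\cite{KS16}]\label{fact:solver}
Given a graph with $m\le2^{O(\Lambda)}$ edges and a feasible $b$, one can compute in time $m\Lambda^{O(1)}$, with high probability, an $x$ with $\norm{x-L^\dagger b}_L\le2^{-c\Lambda}\norm{L^\dagger b}_L$.
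\end{fact}

Kyng, Meierhans and Probst Gutenberg~\cite[Theorem 1.2 and its path-reporting extension]{KMP24} give a deterministic fully dynamic distance oracle for $m$-edge graphs. Its approximation factor is $e^{O(\log^{6/7}m\log\log m)}$, its update time is $e^{O(\log^{20/21}m\log\log m)}$, and it reports paths in polylogarithmic time per edge. We use it in the following form, rebuilding it after every $N$ updates.

\begin{fact}\label{fact:oracle}
There are $\alpha=e^{\Theta(\log^{6/7}n\log\log n)}$ and $\beta=e^{O(\log^{20/21}n\log\log n)}$, and a deterministic oracle for unweighted graphs with $N\le n^{O(1)}$ vertices and $O(N)$ edges, with preprocessing time $N\beta$ and amortized update time $\beta$. Given two vertices, in time $\beta$ it returns either a simple path of at most $\alpha$ edges between them or the answer ``far''. In the latter case their distance exceeds $2\lceil\log_2N\rceil$.
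\end{fact}

We undo any memory changes made by an oracle query, so that answers depend only on the updates.

\begin{fact}[Matrix Chernoff bound~\cite{Tro12}]\label{fact:chernoff}
Let $Y_i$ be independent $N\times N$ matrices with $0\preceq Y_i\preceq S/\rho$ and $\sum_i\Ex Y_i\approx_{1/2}S$. Then $\sum_iY_i\approx_\eps\sum_i\Ex Y_i$, except with probability $2Ne^{-\Omega(\eps^2\rho)}$.
\end{fact}

\begin{fact}\label{fact:coins}
Flip a sequence of coins whose biases may depend on the past. With probability at least $1-2e^{-s}$, at all times the number $h$ of heads and the sum $p$ of the biases so far satisfy $h\le2p+s$ and $p\le2h+2s$.
\end{fact}

This holds because $e^{h-2p}$ and $e^{p/2-h}$ are supermartingales. We always take $s=c\Lambda$.

\section{Slowly Changing Schur Complements via Walk Sampling}\label{sec:schur}

This section builds the graph for one level of the hierarchy. We assume that $\eps$ is below a small constant and that $\log_2N,\ \log_2(1/\eps),\ \log_2\alpha\le\Lambda\le\alpha$.

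\begin{proposition}\label{prop:schur}
Let $G$ have $N=KT\le n^{O(1)}$ vertices, at most three edges at each vertex, and weights in $[1,2^\Lambda]$. Fix a sequence of at most $T$ operations, each of which declares a terminal or deletes an edge between two declared terminals. Let $G_t$ be the graph after $t$ operations. In total time $N(K\alpha/\eps)^{O(1)}\beta$ one can maintain a growing set $C$ that contains the declared terminals, and a graph $H$ on $C$ with weights in $[2^{-O(\Lambda)},2^{O(\Lambda)}]$, such that with high probability:
\begin{enumerate}
\item $L_H\approx_{O(\eps)}\Sc(G_t,C)$ for every $t$;
\item $|C|$ and the total number of edge changes in $H$, counting its initial edges, are at most $(\alpha/\eps)^{O(1)}T$.
\end{enumerate}
\end{proposition}

What matters is that the second bound has no factor $K$. We use the parameters
\[
\ell=\lceil cK\Lambda\rceil,\qquad \rho=c\Lambda/\eps^2,\qquad M=\lceil2\ell\rho\rceil,\qquad \sigma=c\alpha^3\Lambda,\qquad \theta=1/(c\Lambda^3),
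\]
where the constant in $\theta$ is chosen last. Initially $C=C_0$, which contains each vertex independently with probability $1/K$.

\subsection{Sampling the Walks}

Let $I_0=(0,1]$ and $I_j=(2^{j-1},2^j]$ for $1\le j\le\lceil\Lambda\rceil$. For every edge $e=ab$ and every $j$ we draw a \emph{group} of $M$ independent \emph{threads}, each of \emph{mass} $q=|I_j|/M$. There are $n_{\rm thr}=O(N\Lambda M)$ threads in all.

A thread has \emph{origin} $e$ and a uniform \emph{height} $h\in I_j$. If $h\ge w_e$ it is ignored. Otherwise it has two \emph{arms}, which are independent walks in $G$ from $a$ and from $b$. At a vertex $v$, an arm takes the edge $e'$ with probability $(w_{e'}-h)_+/d_v$, and dies with the remaining probability. It also stops once it has visited $\ell$ distinct vertices. The algorithm needs only the order of first visits. The next new vertex can be sampled by solving a linear system on the vertices visited so far, so an arm takes $O(\ell^4)$ time.

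A thread is \emph{live} if both arms visit $C$ and $a,b$ are not both in $C$. Its \emph{ends} are then the first terminals on its two arms. Its \emph{interior} is the set of vertices that the arms visit before these ends, and its \emph{span} is the interior together with the ends. We write $\chi$ for the vector $\chi_{uu'}$ of its ends $u,u'$. As $C$ grows, the interior of a live thread only shrinks.

Between its ends, a live thread uses only edges with a nonterminal endpoint, and these have not been deleted. They have weight at least $\max(1,h)\ge|I_j|$, so
\begin{equation}\label{eq:crude}
q\,\er_{G_t}(u,u')\le q\cdot2\ell/|I_j|\le1/\rho .
\end{equation}

\begin{lemma}\label{lem:mean}
With high probability over $C_0$, the following holds for all $t$ and all $C$ that contain $C_0$ and the terminals declared by time $t$. With expectations taken over the threads,
\[
L_{G_t[C]}+\sum_iq_i\,\Ex\big[\mathbf 1_{i\text{ is live}}\,\chi_i\chi_i^T\big]\approx_\eps\Sc(G_t,C).
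\]
\end{lemma}

\begin{proof}
First ignore the limit of $\ell$ vertices. Excursions with one edge form $G_t[C]$. Consider a longer excursion $P$, with edge weights $w_1,\dots,w_r$. A thread of height $h$ with origin at position $i$ of $P$ follows $P$ with probability $\prod_{j\ne i}(w_j-h)_+$ divided by the degrees of the inner vertices. Summing masses over the groups of an origin integrates over $h$, and
\[
\sum_{i=1}^r\int_0^{w_i}\prod_{j\ne i}(w_j-h)_+\,dh=-\int_0^{\min_jw_j}\frac{d}{dh}\prod_j(w_j-h)\,dh=\prod_jw_j .
\]
So $P$ receives total mass $w(P)$. An excursion with a marked position and its reversal describe the same outcome of a thread, which accounts for the factor $1/2$ in Fact~\ref{fact:schur}. Thus the two sides are equal.

The limit matters only if an arm visits $\ell$ distinct vertices that all avoid $C_0$. Averaged over $C_0$, the expected mass of such threads is at most $2e^{-\ell/K}\sum_iq_i$. By Markov's inequality, with high probability over $C_0$ this expected mass is at most $\eps/N$. Each lost term satisfies $\chi\chi^T\preceq N\,\Sc(G_t,C)$, since resistances within a component are at most $N$.
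\end{proof}

\subsection{Choosing Which Walks to Keep}

\paragraph{The board.}
The shared state, which we call the \emph{board}, consists of $C$, a number $y_v$ for each vertex that starts at $1/\ell$, and a family of layers. A \emph{scale} is a power of two between $\Delta_0=2^{-\lceil c\Lambda\rceil}$ and $M$. Each scale $\Delta$ has $\lceil c\Lambda\rceil$ \emph{layers} $F_{\Delta,r}$, so there are $J=O(\Lambda^2)$ layers in all.

A layer is an initially empty set of \emph{links}. A link records the ends, interior and span that a thread had when it created the link, and we view it as an edge between those ends. A link is \emph{open}, \emph{closed} or \emph{destroyed}, and moves only forward in this list. Deleting an edge of $G$ destroys every link whose span contains an endpoint of that edge. We run the oracle of Fact~\ref{fact:oracle} on the open links of each layer.

\paragraph{The state of a thread.}
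Each thread has a scale $\Delta$, initially $\Delta_0$, and a rate $p=\min(1,\rho\sigma q\Delta)$. Whenever its scale is set, a fresh coin of bias $p$ decides whether it is \emph{selected}. A thread is \emph{silent} until it writes on the board, and is discarded afterwards. A \emph{witness} for a thread consists of one path in each layer of its scale, joining its current ends by at most $\alpha$ undestroyed links. A silent live thread is \emph{pending} if $p<1$ and it does not hold a witness. It is \emph{exhausted} once it has passed $B=\lceil2\ell n_{\rm thr}/T\rceil$ tests in Algorithm~\ref{alg:refresh}.

\begin{algorithm}[ht]
\caption{$\mathrm{Refresh}(i)$}\label{alg:refresh}
\textbf{Input:} A pending thread $i$ with mass $q$ and scale $\Delta$.

While $p<1$:
\begin{enumerate}
\item If $i$ is not exhausted, query its ends in every layer of scale $\Delta$. If all layers return paths, then $i$ \emph{passes} the test and stores them as its witness. With probability $\eps/(2B)$ it \emph{reports}, which closes all links on these paths. In either case, stop.
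\item Otherwise $i$ \emph{fails}. Let $r$ be the first layer that answered ``far'', or $r=1$ if $i$ is exhausted. Consult a coin $\xi_{i,\Delta,r}$ of bias $q\Delta$. On heads, $i$ \emph{posts}:
\begin{enumerate}
\item Add a link for $i$ to $F_{\Delta,r}$. It is closed if $i$ is exhausted, and open otherwise.
\item For each $v$ in the interior of the link, \emph{promote} $v$ to $C$ with probability $\min(1,\theta y_v)$, and then multiply $y_v$ by $1+\theta$.
\item Stop.
\end{enumerate}
\item Double $\Delta$, recompute $p$, and decide afresh whether $i$ is selected.
\end{enumerate}
\end{algorithm}

At the start and after each operation, we refresh the pending thread of smallest index until none is pending. Reporting and posting are the two ways to write on the board. The graph $H$ consists of $G_t[C]$ and, for each silent, live and selected thread, an edge of weight $q/p$ between its ends.

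\subsection{Accuracy}

We first show that witnesses certify small resistance, however the terminals were chosen.

\begin{lemma}\label{lem:sound}
With high probability, for all $t,\Delta,u,u'$: if after operation $t$ every layer of scale $\Delta$ joins $u$ and $u'$ by at most $\alpha$ undestroyed links, then $\er_{G_t}(u,u')\le\sigma\Delta$.
\end{lemma}

\begin{proof}
The walk that created an undestroyed link lies in $G_t$. So we may fix $t,\Delta$ and connected $u,u'$ with $R=\er_{G_t}(u,u')>\sigma\Delta$. Let $f:V\to[0,1]$ be the potential with $f(u)=0$, $f(u')=1$ and energy $1/R$ in $G_t$. Put $\delta=1/(6\alpha)$, taking $\alpha$ to be an integer.

Call a thread \emph{bad} if $f$ changes by at least $2\delta$ across its origin and the origin is in $G_t$, or if one of its arms, using only edges of $G_t$, reaches a value of $f$ at least $2\delta$ away from its starting value. This depends only on the thread's own walks. On any path of at most $\alpha$ undestroyed links from $u$ to $u'$, some link changes $f$ by at least $6\delta$, and it came from a bad thread.

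We claim that the expected mass of bad threads is $O(\alpha^3\Lambda/R)$. The origins contribute at most $1/(4\delta^2R)$. For the arms, fix a height $h$, and let $Q$ be the transition matrix of an arm. Let $\kappa_v=\sum_{e\ni v}\min(h,w_e)$, with sums and degrees taken in $G$. Then $d^T=\kappa^T+d^TQ$. So if arms start according to the measure $\kappa$, the expected number of visits to any vertex $z$ is at most $d_z$. It follows that the expected number of traversals of a walk $P$ of $G_t$ is at most its weight $w(P)$ in $G_t$, because degrees in $G_t$ are no larger than in $G$.

A bad arm travels between $U=\{f\le j\delta\}$ and $U'=\{f\ge(j+1)\delta\}$ for some $0\le j<6\alpha$. It therefore traverses an excursion between $U$ and $U'$ for the terminal set $U\cup U'$. By Fact~\ref{fact:schur}, these excursions have total weight at most $2/(\delta^2R)$. So bad arms have $\kappa$-measure $O(\alpha^3/R)$. The number of origins at $v$ with weight above $h$ is at most $\kappa_v/h$. Hence the density of bad mass at height $h$ is $O(\alpha^3/(Rh))$. Heights below $N^{-2}$ have total mass $O(1/N)=O(1/R)$, and integrating over the other heights proves the claim.

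Let $Z$ be the sum of $q\Delta$ over the bad threads with $\rho\sigma q\Delta<1$. Only these bad threads can post at scale $\Delta$. By the claim and the choice of $\sigma$, $\Ex Z\le1/8$. The terms are independent and at most $1/\rho$, so $Z\le1/2$ with high probability. Now condition on the walks, and regard all coins $\xi$ as drawn in advance. Independently for each $r$, with probability at least $1/2$ none of these threads has $\xi_{i,\Delta,r}$ equal to heads. So with high probability some layer of scale $\Delta$ has no link from a bad thread. A union bound completes the proof.
\end{proof}

The set $C$ depends on the threads, so we cannot apply Fact~\ref{fact:chernoff} directly. We condition on the board, and use the rectangle property of communication protocols~\cite{KN97}.

\begin{lemma}\label{lem:accuracy}
With high probability, $L_H\approx_{O(\eps)}\Sc(G_t,C)$ for every $t$.
\end{lemma}

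\begin{proof}
Fix $t$. The \emph{transcript} $\pi$ consists of $C_0$, the promotion coins, and the list of which threads wrote what during which operation, up to operation $t$. It determines the board at every moment.

While the board is unchanged, pending threads are refreshed in order of index until one of them writes. So each thread can be simulated from $\pi$ and its own randomness: in each such period it is refreshed exactly when it is pending and its index is at most that of the next writer, if there is one. By induction on the periods, the transcript equals $\pi$ if and only if $C_0$ and the promotion coins agree with $\pi$ and every simulated thread writes exactly as $\pi$ says. This is a product event. Conditioned on $\pi$, the threads are therefore independent.

Consider a thread that is silent in $\pi$, and fix its height and arms. Its sequence of tests and its final scale are then determined by $\pi$. It stays silent if all its reporting and posting coins are tails. Their biases sum to at most
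\[
B\cdot\frac{\eps}{2B}+\sum_{\Delta:\ \rho\sigma q\Delta<1}q\Delta\le\frac\eps2+\frac2{\rho\sigma}\le\eps .
\]
So conditioning on $\pi$ multiplies the law of its height and arms by a factor in $[1-\eps,(1-\eps)^{-1}]$. It does not affect the selection coins, which play no role in writing.

With high probability, $\pi$ satisfies the conclusions of Lemmas~\ref{lem:mean} and~\ref{lem:sound} up to time $t$, and by Fact~\ref{fact:coins} each group has at most $2\eps M+s\le3\eps M$ writers. These are properties of $\pi$ alone. Condition on such a $\pi$, and put $S=\Sc(G_t,C)$. A silent thread contributes $(q/p)\chi\chi^T$ to $L_H$ if it is live and selected. By Lemma~\ref{lem:mean} and the previous paragraph, the conditional mean of $L_H$ is $\approx_{O(\eps)}S$.

If a live silent thread has $p<1$, it holds a witness. Its contribution is then at most $(q/p)\sigma\Delta\,S=S/\rho$. If $p=1$, the same bound follows from~\eqref{eq:crude}. Split the fixed term $L_{G_t[C]}\preceq S$ into $\lceil\rho\rceil$ equal parts, and apply Fact~\ref{fact:chernoff}.
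\end{proof}

\subsection{The Number of Changes}

In this subsection we condition on $C_0$ and on all heights and arms. We apply Fact~\ref{fact:coins} to the coins in the order in which they are consulted, with a union bound over vertices, threads and prefixes of arms. Let $n_{\rm link}$, $n_{\rm des}$ and $n_{\rm pass}$ count the links created, the links destroyed and the tests passed so far.

\begin{lemma}\label{lem:count}
Every vertex is in the interior of at most $\gamma=O(\Lambda/\theta)$ links. With high probability, $|C|$ and $n_{\rm link}$ are at most $(\alpha/\eps)^{O(1)}T$.
\end{lemma}

\begin{proof}
After $O(\theta^{-1}\log(\ell/\theta))$ multiplications we have $\theta y_v\ge1$, and then $v$ is promoted. This gives $\gamma$. Each end of a link is adjacent to its interior, so each vertex is in at most $4\gamma$ spans. Hence $n_{\rm des}\le8\gamma T$.

\emph{Terminals.} Fix a prefix of an arm. As long as it has no terminal, all promotion coins of its vertices were tails. Their biases sum to $\sum_v(y_v-1/\ell)$ over the prefix, so $\sum_vy_v\le1+2s$ by Fact~\ref{fact:coins}. An interior is the union of two such prefixes, so the promotion coins of one post have total bias $O(\theta\Lambda)$. With high probability $|C_0|\le2T+s$, and Fact~\ref{fact:coins} gives
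\begin{equation}\label{eq:C}
|C|=O(\Lambda T+\theta\Lambda\,n_{\rm link}).
\end{equation}

\emph{Passes.} Each pass that uses a link closes it with probability $\eps/(2B)$, and the oracle returns only open links. So each link is used by $O(\Lambda B/\eps)$ passes. A thread becomes pending only when its arms gain a terminal, which happens at most $2\ell$ times including the start, or when a link of its witness is destroyed. Thus $n_{\rm pass}\le2\ell n_{\rm thr}+O(\Lambda B/\eps)\,n_{\rm des}$, and
\begin{equation}\label{eq:pass}
n_{\rm pass}/B\le T+O(\Lambda\gamma T/\eps).
\end{equation}

\emph{Links.} The open links of a layer contain no cycle of length at most $2\lceil\log_2N\rceil$. Otherwise the oracle could not have answered ``far'' when the newest link of the cycle was posted. A graph on $C$ with $2|C|$ edges has a subgraph of minimum degree three, and hence has such a cycle. So each layer has at most $2|C|$ open links.

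There are at most $n_{\rm pass}/B+s$ reports, and each closes at most $\alpha J$ links. At most $n_{\rm pass}/B$ threads are exhausted, and each posts at most once. With~\eqref{eq:pass}, this gives
\[
n_{\rm link}\le2J|C|+\alpha J(n_{\rm pass}/B+s)+n_{\rm pass}/B+n_{\rm des}\le O(\Lambda^2)|C|+(\alpha/\eps)^{O(1)}T .
\]
Substitute~\eqref{eq:C}. The coefficient of $n_{\rm link}$ on the right is $O(\theta\Lambda^3)$, which is at most $1/2$ by the choice of $\theta$. Both bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:schur}]
Accuracy is Lemma~\ref{lem:accuracy}. The edges of $G_t[C]$ cause $O(|C|)$ changes. With high probability no thread is selected at scale $\Delta_0$, because $\rho\sigma\Delta_0\sum_iq_i$ is tiny.

Every other selection follows a failure. A failure leads to a post with probability $q\Delta$, and to a selection with probability at most $2\rho\sigma q\Delta$. Applying Fact~\ref{fact:coins} twice, the number of selections is $O(\rho\sigma(n_{\rm link}+\Lambda))$. Now restrict to failures of threads that have a given vertex $v$ in their interior. These lead to at most $\gamma$ posts, and hence to $O(\rho\sigma(\gamma+\Lambda))$ selections.

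A selection causes one insertion into $H$ and at most one final deletion. In between, the edge changes only when a vertex of the thread's interior becomes a terminal, and that vertex was already interior at the time of selection. So the total number of changes is $O(\rho\sigma(n_{\rm link}+(\gamma+\Lambda)(|C|+1)))$. Lemma~\ref{lem:count} gives the stated bound.

For the running time, store with each vertex the threads and links that contain it, and with each link the witnesses that use it. Each thread is updated at most $2\ell$ times for new terminals, takes $B+O(\Lambda)$ tests, and writes at most once. The quantities $\ell$, $B$ and $n_{\rm thr}/N$ are all $(K\alpha/\eps)^{O(1)}$.
\end{proof}

\section{Dynamic Solvers for Dense Vectors}\label{sec:solver}

We treat the two parts of Theorem~\ref{thm:main} separately, as the \emph{demand problem} and the \emph{offset problem}. An instance is \emph{$\Lambda$-bounded} if its weights lie in $[2^{-\Lambda},2^\Lambda]$ and its demands or offsets are at most $2^\Lambda$ in absolute value. An answer has \emph{error $(\delta,\tau')$} if it gives $\nu$ to within $\delta\nu+\tau'$. In the demand problem we also require the potentials on $S$ to be within $\delta\nu+\tau'$ of $L^\dagger b$ in the seminorm of $\Sc(G,S)$. By the definition of the Schur complement, they then extend to a vector $\tilde x$ as in the theorem. We put $\tau=2^{-\Lambda}$.

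\subsection{Phases}

An update has size $1$, and a query has size $1+|S|$. We build a structure $\mathcal D(\mu)$ that starts from the empty instance and accepts operations of total size $\mu$. If $\mu\le K$, it answers every query by Fact~\ref{fact:solver}. Otherwise let $T=\lceil\mu/K\rceil$. The fewer than $K$ queries of size above $T$ are also answered from scratch. The other operations are split into at most $K+1$ \emph{phases}, each of total size at most $2T$.

At the start of a phase we reduce the degrees. Replace each vertex by a path of copies, one for each incident edge, and let the first copy keep the name and demand of the vertex. The path edges have weight $2\mu^22^\Lambda/\eps^2$ and offset zero. Later insertions attach to the named copies. The next lemma is proved in Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:degree}
Throughout the phase, an answer with error $(\delta,\tau')$ for the modified instance, where $\delta\le1$, is an answer with error $(O(\delta+\eps),O(\tau'))$ for the true instance.
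\end{lemma}

We work with the modified instance from now on. Its edges at the start of the phase are \emph{old}, and edges inserted later are \emph{new}. Let $G^\circ$ be the graph of surviving old edges, and let $G^+$ be $G^\circ$ together with the new edges. Every vertex touched by an update or query is declared a terminal. A touched vertex outside $G^\circ$ is simply an isolated terminal.

After scaling the weights and padding with isolated vertices, we run Proposition~\ref{prop:schur} on $G^\circ$, with $6T$ in place of $T$ and $O(\Lambda)$ in place of $\Lambda$. Let $H^+$ be $H$ together with the new edges. By Fact~\ref{fact:schur},
\begin{equation}\label{eq:Hplus}
L_{H^+}\approx_{O(\eps)}\Sc(G^+,C).
\end{equation}
Each phase passes an instance on $H^+$ to a fresh recursive structure. It remains to say what its demands or offsets are.

\subsection{Demands}

A \emph{reference} is computed at a query. It consists of a flow $\phi$ on $G^\circ$ with $\dv\phi=b$ outside $C$, and a potential $x$ that vanishes on $C$. Let $\nu_0=\norm{\nabla x}$ at that moment, and let $\eta=\eps^2/20$. We require that $\norm{\phi-\nabla x}\le\eta\nu_0$, and that $\nu_0$ be at most $1+\eta$ times the least norm of a flow with divergence $b$ outside $C$.

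To compute a reference, contract $C$ to one vertex, apply Fact~\ref{fact:solver}, and route the remaining demand along a spanning forest. The system is feasible, because a component of $G^\circ$ without terminals is a component of $G^+$. Forest routing costs at most a factor $2^{O(\Lambda)}$ in norm, which the accuracy of the solver absorbs.

Afterwards, $\phi$ denotes the restriction of this flow to the surviving old edges. The demand passed down is
\[
b'=b-\dv\phi .
\]
Updates touch only terminals, so $b'$ is supported on the current $C$, and each update changes at most two of its entries. At queries it is feasible for $G^+$, and hence for $H^+$.

Write $x=x^\perp+x^h$, where $x^h$ is the harmonic extension in $G^\circ$ of the values of $x$ on the current $C$, taken to be zero on components without terminals. Then $x^\perp$ vanishes on $C$, and the two gradients are orthogonal. So
\begin{equation}\label{eq:drop}
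\mathrm{drop}:=\nu_0^2-\norm{\nabla x^\perp}^2=\sum_{uv\text{ deleted since the reference}}w_{uv}(x_u-x_v)^2+x^T\Sc(G^\circ,C)\,x ,
\end{equation}
where the sum is over old edges. We never compute $x^\perp$. Replacing $\Sc(G^\circ,C)$ by $L_H$ gives an estimate of $\mathrm{drop}$ within a factor of two, and this estimate is updated in constant time per change to $H$.

\begin{algorithm}[ht]
\caption{$\mathrm{Solve}(S)$}\label{alg:solve}
\textbf{Input:} A set $S$ of vertices, at a time when $b$ is feasible.

\textbf{Output:} An estimate of $\nu$, and potentials on $S$.
\begin{enumerate}
\item Declare the vertices of $S$ to be terminals.
\item Compute a new reference and pass down the new $b'$ if this is the first query of the phase, or if $\nu_0>\tau$ and the estimate of $\mathrm{drop}$ exceeds $\eps^2\nu_0^2$.
\item Query the recursive structure on $S$, obtaining $\tilde\nu'$ and $\tilde y\in\mathbb R^S$.
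\item Return $(\nu_0^2+\tilde\nu'^2)^{1/2}$ and $\tilde y$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:demand}
A phase computes $O(\Lambda/\eps^2)$ references. If the recursive answer has error $(\delta,\tau')$ with $\delta\le1$, then Algorithm~\ref{alg:solve} has error $(O(\delta+\eps),O(\tau'+\tau))$.
\end{lemma}

\begin{proof}
Suppose that a reference is replaced, so that $\mathrm{drop}\ge\eps^2\nu_0^2/2$. The flow $\phi-\nabla x^h$ on $G^\circ$ has divergence $b$ outside the current $C$, and its norm is at most $\norm{\nabla x^\perp}+\eta\nu_0$. So the new value of $\nu_0$ is at most
\[
(1+\eta)\big(\sqrt{1-\eps^2/2}+\eta\big)\nu_0\le(1-\eps^2/8)\nu_0 .
\]
Since $\nu_0$ starts below $2^{O(\Lambda)}$ and replacements stop once $\nu_0\le\tau$, the first claim follows.

A new reference has $\mathrm{drop}=0$, and $\mathrm{drop}\le\nu_0^2$ always. So after Step 2 we have $\mathrm{drop}\le2\eps^2\nu_0^2+\tau^2$. Put $\omega=\eps\nu_0+\tau$. By~\eqref{eq:drop},
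\[
\norm{\phi-\nabla x^\perp}\le\eta\nu_0+\sqrt{\mathrm{drop}}=O(\omega),\qquad \big|\nu_0-\norm{\nabla x^\perp}\big|=O(\omega).
\]
These bounds also hold in $G^+$, because $\phi$ and $\nabla x^\perp$ vanish on new edges.

Now work in $G^+$. Let $x^*=L^\dagger b$, $y=L^\dagger b'$ and $\nu'=\norm{\nabla y}$. The flows $\nabla x^*$ and $\Pi\phi+\nabla y$ are gradients with the same divergence, so they are equal. Hence
\begin{equation}\label{eq:split}
\norm{\nabla(x^*-x^\perp-y)}=\norm{\Pi(\phi-\nabla x^\perp)}=O(\omega).
\end{equation}
The inner product of $\nabla x^\perp$ and $\nabla y$ is $(x^\perp)^Tb'$. This is zero, as the two vectors have disjoint supports. It follows that
\[
\big|\nu-(\nu_0^2+\nu'^2)^{1/2}\big|=O(\omega).
\]
In particular $\nu_0$ and $\nu'$ are $O(\nu+\tau)$, and $\omega=O(\eps\nu+\tau)$. Since $x^\perp$ vanishes on $S\subseteq C$, equation~\eqref{eq:split} also shows that $y$ is within $O(\omega)$ of $x^*$ in the seminorm of $\Sc(G^+,S)$. Finally, by Fact~\ref{fact:schur} and~\eqref{eq:Hplus}, the recursive answer gives $\nu'$ and the restriction of $y$ to $S$ to within $O((\delta+\eps)\nu'+\tau')$.
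\end{proof}

\subsection{Offsets}

Here $\nu=\min_x\norm{\nabla x-wg}$, where $wg$ is the flow with entries $w_eg_e$. This equals $(\norm{wg}^2-\norm{\Pi(wg)}^2)^{1/2}$, and the demand structure can estimate the second term. However, the subtraction loses all relative accuracy when $\nu$ is small. We therefore use a second recursion, in which the demand structure only decides when to recompute.

In this subsection $\Pi$ refers to the current $G^\circ$. A reference is now a potential $x$ whose residual $\psi=wg-\nabla x$ on $G^\circ$ satisfies $\norm{\Pi\psi}\le\tau$. Fact~\ref{fact:solver} provides one, and its entries are at most $2^{O(\Lambda)}$ after a shift on each component. Afterwards $\psi$ is restricted to the surviving old edges, and $\norm\psi$ is maintained exactly. The instance passed down has offset zero on the edges of $H$, and offset $g'_e=g_e-(x_u-x_v)$ on each new edge $e=uv$. Here $x=0$ outside $G^\circ$.

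With each reference we start a fresh demand structure, the \emph{monitor}, on the graph $G^\circ$ with the demand $\dv\psi$. This demand is always feasible, and a deletion changes two of its entries. The monitor has error $(1/2,\tau)$, and returns an estimate $\tilde\omega$ of $\omega=\norm{\Pi\psi}$. We compute a new reference at the first query of the phase, and at any later query with $\tilde\omega>3\eps\norm\psi+4\tau$. We then obtain the recursive estimate $\tilde\nu'$ and return $(\norm\psi^2+\tilde\nu'^2)^{1/2}$.

\begin{lemma}\label{lem:offset}
A phase computes $O(\Lambda/\eps^2)$ references. If the recursive answer has error $(\delta,\tau')$ with $\delta\le1$, then the returned value has error $(O(\delta+\eps),O(\tau'+\tau))$.
\end{lemma}

\begin{proof}
When a reference is replaced, $\norm\psi\ge\omega>2\eps\norm\psi+2\tau$. The new residual has squared norm at most $\norm\psi^2-\omega^2+\tau^2\le(1-4\eps^2)\norm\psi^2$. Deletions never increase $\norm\psi$, which starts below $2^{O(\Lambda)}$. This gives the first claim.

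Whenever an answer is returned, $\omega\le6\eps\norm\psi+10\tau$. Substituting $x+y$ for the unknown potential gives
\[
\nu^2=\min_y\Big(\norm{\nabla y-\psi}_{\rm old}^2+\norm{\nabla y-wg'}_{\rm new}^2\Big),
\]
where the subscripts restrict the norm to old or new edges. Replacing $\psi$ by $\psi-\Pi\psi$ changes $\nu$ by at most $\omega$. The first term then becomes $\norm\psi^2-\omega^2+\norm{\nabla y}^2_{\rm old}$, by orthogonality. Therefore $|\nu-(\norm\psi^2+\nu'^2)^{1/2}|\le2\omega$, where
\[
\nu'^2=\min_{y\in\mathbb R^C}\Big(y^T\Sc(G^\circ,C)\,y+\norm{\nabla y-wg'}^2_{\rm new}\Big).
\]
In particular $\norm\psi$ and $\nu'$ are $O(\nu+\tau)$, so $\omega=O(\eps\nu+\tau)$. Replacing $\Sc(G^\circ,C)$ by $L_H$ changes $\nu'$ by a factor $1\pm O(\eps)$, and gives the recursive instance.
\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run every level with accuracy $\eps/\alpha$, and start from $\Lambda=c\log n$. A reference changes $O(|C|+T)$ demands or $O(T)$ offsets of the recursive instance. By Proposition~\ref{prop:schur} and Lemmas~\ref{lem:demand} and~\ref{lem:offset}, a phase therefore passes down operations of total size at most $\Gamma\mu/K$, where $\Gamma=(\alpha/\eps)^{O(1)}\ge\alpha$ does not depend on $K$. The recursive structure is $\mathcal D(\lceil\Gamma\mu/K\rceil)$. Choose
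\[
K=\big\lceil2\Gamma\exp\sqrt{\log n\log\Gamma}\big\rceil .
\]
Since $\mu\le n^{O(1)}$, the depth is $d=O(1+\sqrt{\log n/\log\Gamma})=O(\log^{1/14}n)$.

The recursive instance of a $\Lambda$-bounded instance is $O(\Lambda)$-bounded. So at every level, including the levels inside monitors, $\Lambda\le2^{O(d)}\log n\le\alpha$, as Section~\ref{sec:schur} requires. Errors grow by a constant factor per level. The final relative error is thus $2^{O(d)}\eps/\alpha\le\eps$, and the final additive error is $2^{O(d)}$ times the initial $\tau$. The same argument applies to a monitor, which we start with a constant multiple of the current $\Lambda$.

Every component receives operations that are independent of its own randomness. The input of Proposition~\ref{prop:schur} is determined by the input of its level. A recursive answer is only passed upward. The answers of a monitor decide only when that monitor is discarded. There are $n^{O(1)}$ components and solver calls, so with high probability all of them succeed.

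For the demand problem, the total time $t(\mu)$ of $\mathcal D(\mu)$ satisfies
\[
t(\mu)\le\mu K^{O(1)}\beta+(K+1)\,t(\lceil\Gamma\mu/K\rceil).
\]
Hence $t(\mu)/\mu\le K^{O(1)}(4\Gamma)^d\beta$, which is $\beta\exp(O(\sqrt{\log n\log\Gamma}))$. As $\log\Gamma=O(\log^{6/7}n\log\log n+\log(1/\eps))$ and $13/14<20/21$, this is at most~\eqref{eq:time}. For the offset problem, the first term of the recurrence also pays for $K^{O(1)}$ monitors of size $O(\mu)$. This at most squares the bound, up to a factor $K^{O(1)}$. When the total size is not known in advance, we restart whenever it doubles, and reinsert the current instance.
\end{proof}

Because the energy is maintained so accurately, we can differentiate it to see where the current flows.

\begin{corollary}\label{cor:heavy}
For integer weights and demands, within the time bound~\eqref{eq:time} one can also list, whenever $b$ is feasible and nonzero, $O(\eps^{-1}\log n)$ edges that include every edge carrying at least an $\eps$ fraction of the energy of the electrical flow.
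\end{corollary}

\begin{proof}
Let $x=L^\dagger b$. For a set $F$ of edges, run a copy of the structure in which the weights of $F$ are multiplied by $1+\delta$. Since $0\preceq L_F\preceq L$,
\[
b^T(L+\delta L_F)^\dagger b=\nu^2-\delta\,x^TL_Fx\pm\delta^2\nu^2 .
\]
With accuracy $\delta^2$, we therefore learn the energy on $F$ to within $O(\delta)\nu^2$. Take $\delta=\eps/c$.

The rest is the standard recovery of heavy hitters~\cite{CM05}. Name each edge by its insertion time, and hash the names pairwise independently into $\lceil20/\eps\rceil$ buckets. For each bucket and each bit position, let $F$ be the edges of the bucket whose names have that bit set. Suppose that $e$ carries energy at least $\eps\nu^2$. With probability at least $1/2$, the other edges of its bucket carry at most $\eps\nu^2/10$. Comparing the estimates with $\eps\nu^2/2$ then spells out the name of $e$. Use $O(\log n)$ independent hash functions.
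\end{proof}

\section{Maintaining $k$-Step Walks}\label{sec:walks}

Ignore isolated vertices, and put $\mathcal A=D^{-1/2}AD^{-1/2}$, $\hat x=D^{1/2}x$ and $\hat b=D^{-1/2}b$. The quantities in Theorem~\ref{thm:walks} are $\hat x^T(I-\mathcal A^k)\hat x$ and $\hat b^T(I-\mathcal A^k)^\dagger\hat b$. We reach them through two operators. The first is $X=I-\mathcal A$, the normalized Laplacian of $G$. The second is $X=I-\mathcal A^2$. As in~\cite{JKPS17}, we use the fact that $L_{G^2}$ is the Schur complement of the bipartite double cover of $G$ onto one side.

\begin{lemma}\label{lem:forms}
Let $X$ be either operator, let $1\le r\le n^{O(1)}$, let $Z=rX$, and let $t>0$ be a constant. For any constant $\delta>0$, each of the values
\[
\hat x^T\,tZ(I+tZ)^{-1}\hat x,\qquad\hat b^T(I+tZ)^{-1}\hat b,\qquad\hat b^TZ^\dagger\hat b,\qquad\hat b^T\hat b
\]
can be maintained with relative error $\delta$ and additive error $n^{-c}$ in the time of Theorem~\ref{thm:walks}. The third requires $\hat b$ to be in the range of $X$.
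\end{lemma}

\begin{proof}
Take $G$ or its double cover, according to $X$. Let $a=1/(tr)$. Join a new vertex $z$ to each vertex $v$, on one side only in the double cover, by an edge of weight $ad_v$. Give this edge the offset $x_v$, and give all other edges offset zero. The offset problem then has
\[
\nu^2=\min_f\big(f^TXf+a\norm{f-\hat x}_2^2\big)=a\,\hat x^T\,tZ(I+tZ)^{-1}\hat x .
\]
With demands $b$ on the neighbors of $z$ and the balancing demand at $z$, the demand problem has $\nu^2=\hat b^T(X+aI)^{-1}\hat b=a^{-1}\hat b^T(I+tZ)^{-1}\hat b$. Without $z$ it has $\nu^2=r\,\hat b^TZ^\dagger\hat b$. Each update changes $O(1)$ edges and demands of these instances, so Theorem~\ref{thm:main} applies. The last value is $\sum_vb_v^2/d_v$, which is maintained directly.
\end{proof}

For $r\in\{1,\frac32,2,\frac52,\dots\}$ and $\zeta\in[0,\infty]$, define
\[
F_r(\zeta)=1-(1-\zeta/r)_+^{\,r},\qquad h_r(\zeta)=(1+1/\zeta)F_r(\zeta),
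\]
with limits taken at the endpoints. Since $\zeta/(1+\zeta)\le1-e^{-\zeta}\le F_r(\zeta)\le\min(1,\zeta)$, we have $1\le h_r\le2$. The next lemma, proved in Appendix~\ref{sec:deferred}, is what removes the dependence on $k$.

\begin{lemma}\label{lem:rational}
For each $\eps>0$ there are finitely many positive constants $t_j\ne1$ with the following property. For every $r$, each of $h_r$, $1/h_r$ and $1/(2-F_r)$ is within $\eps$ on $[0,\infty]$ of a function $c_0+\sum_jc_j/(1+t_j\zeta)$. The coefficients are bounded independently of $r$, and can be computed from a constant number of values of the function.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:walks}]
For $k=1$, maintain $x^TLx$ directly and use Theorem~\ref{thm:main} for $b$. Let $k\ge2$, and ignore additive errors for now. We use the identities
\[
\frac{\zeta}{1+\zeta}\cdot\frac1{1+t\zeta}=\frac1{t-1}\Big(\frac{t\zeta}{1+t\zeta}-\frac{\zeta}{1+\zeta}\Big),\qquad
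\Big(1+\frac1\zeta\Big)\frac1{1+t\zeta}=\frac1\zeta+\frac{1-t}{1+t\zeta}.
\]
Multiply the approximation of $h_r$ by $\zeta/(1+\zeta)$. By the first identity, $F_r$ is within relative error $\eps$ of a bounded combination of the functions $t\zeta/(1+t\zeta)$. Each of these is $O(F_r)$, with a constant that depends only on $\eps$. So Lemma~\ref{lem:forms}, with a small enough constant $\delta$, maintains $\hat x^TF_r(Z)\hat x$ with relative error $2\eps$.

Similarly, multiply the approximation of $1/h_r$ by $1+1/\zeta$. By the second identity, $1/F_r$ is within relative error $2\eps$ of a bounded combination of $1$, $1/\zeta$ and the functions $1/(1+t\zeta)$. Each of these is at most $2/F_r$. So we can maintain $\hat b^TF_r(Z)^\dagger\hat b$ with relative error $3\eps$ when $\hat b$ is in the range of $X$. We can also maintain $\hat b^T(2I-F_r(Z))^{-1}\hat b$ to within $2\eps\,\hat b^T\hat b$, for any $\hat b$.

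Let $\lambda\in[-1,1]$ be an eigenvalue of $\mathcal A$. For $X=I-\mathcal A$ and $r=k$, the corresponding eigenvalue of $F_r(Z)$ is $1-\lambda_+^k$. For $X=I-\mathcal A^2$ and $r=k/2$, it is $1-|\lambda|^k$. The second choice settles even $k$. For odd $k$ and $\lambda<1$,
\[
1-\lambda^k=2(1-\lambda_+^k)-(1-|\lambda|^k),\qquad
\frac1{1-\lambda^k}=\frac1{1-\lambda_+^k}+\frac1{1+|\lambda|^k}-\frac1{1+\lambda_+^k},
\]
and the first identity also holds at $\lambda=1$. We can maintain the form of every term on the right. Each term is at most twice the left side, and $1\le2/(1-\lambda^k)$. So both answers have relative error $O(\eps)$, and we rescale $\eps$.

Finally, $1-\lambda^k$ has the same zeros as $1-\lambda$ for odd $k$, and is at least half as large. For even $k$ the same holds with $1-\lambda^2$. The edges of $G$ and $G^2$ have weight at least $n^{-O(1)}$, and $x$ is integral. So $x^TL_{G^k}x$ is either zero or at least $n^{-O(1)}$. The same is true of $b^TL_{G^k}^\dagger b\ge\hat b^T\hat b/2$. The additive errors are thus negligible, once tiny estimates are rounded to zero.
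\end{proof}

\appendix
\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Let $\Phi(x)=\sum_{e=uv}w_e(x_u-x_v-g_e)^2$ for the true instance, and let $\Phi'$ be the same function for the modified instance. Giving all copies of $v$ the value $x_v$ extends any $x$ to a potential $f$ with $\Phi'(f)=\Phi(x)$.

Conversely, let $f$ be any potential on the copies, and let $x$ be its restriction to the named copies. The difference of $x$ across a true edge differs from that of $f$ by a sum of differences along at most $2\mu$ path edges. Let $W$ be the weight of a path edge. By Cauchy--Schwarz, the square of this sum is at most $2\mu\Phi'(f)/W$. There are at most $\mu$ true edges, each of weight at most $2^\Lambda$. The triangle inequality gives
\[
\Phi(x)^{1/2}\le\Phi'(f)^{1/2}+\big(2\mu^22^\Lambda\Phi'(f)/W\big)^{1/2}=(1+\eps)\Phi'(f)^{1/2}.
\]
This proves the claim for the offset problem. With zero offsets, it shows that the Schur complement of the modified graph onto the named copies is $\approx_{O(\eps)}L$. The demands and the queried vertices lie on named copies, so Fact~\ref{fact:schur} gives the claim for the demand problem.
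\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rational}]
Let $\mathcal V$ be the span of the constants and the functions $1/(1+t\zeta)$ with $t>0$ and $t\ne1$, inside the continuous functions on the compact space $[0,\infty]$. The product of two such functions with different $t$ lies in $\mathcal V$, by partial fractions. The square of one lies in the closure of $\mathcal V$, since $1/(1+t\zeta)$ depends continuously on $t$ in the uniform norm. So the closure is an algebra. It separates points, and $\mathcal V$ is dense by the Stone--Weierstrass theorem.

Next we check that the functions in the lemma form a bounded equicontinuous family. For $r\ge2$, the derivative $F_r'(\zeta)=(1-\zeta/r)_+^{r-1}$ lies in $[0,1]$ and is $1$-Lipschitz. So $F_r$ and $F_r(\zeta)/\zeta=\int_0^1F_r'(u\zeta)\,du$ are both $1$-Lipschitz, and $h_r$ is their sum. At infinity, $|F_r-1|\le e^{-\zeta}$ and $|h_r-1|\le e^{-\zeta}+1/\zeta$. The values $r=1$ and $r=3/2$ add only finitely many continuous functions. Taking reciprocals preserves equicontinuity, because $h_r$ and $2-F_r$ lie in $[1,2]$.

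There is therefore a single finite grid in the variable $1/(1+\zeta)\in[0,1]$ on which piecewise linear interpolation approximates every function of the family to within $\eps/2$. The interpolant is a combination of fixed hat functions, whose coefficients are the values at the grid points and are at most $2$. Replace each hat function, once and for all, by a sufficiently close element of $\mathcal V$.
\end{proof}

\end{document}
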